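\documentclass[12pt]{amsart}
\usepackage[mathscr]{eucal}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\X}{\mathscr{X}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ddb}{\sqrt{-1}\,\partial\bar\partial}

\title{Ricci Metrics and Log Terminal Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction and Statement}

All varieties are complex. The {\it filling-in problem} asks how singular the limit
of a family of projective manifolds has to be. Wang \cite{wang1}, \cite{wang2}
proposed to read the answer from a K\"ahler metric on the base: the mildly singular
limits should be those at finite distance, and the metric completion of a moduli
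space should again be a moduli space. For Calabi-Yau families over a disk, finite
Weil-Petersson distance is equivalent to a filling-in with canonical singularities
after base change \cite{wang1}, \cite{tosatti}, \cite{tak1}. Completions were studied
in \cite{zhang}, and the Hodge theoretic criterion in several parameters was recently
proved in \cite{monnee}.

For canonically polarized manifolds the Weil-Petersson metric does not serve this
purpose, since already reducible nodal curves lie at finite distance. Wang
\cite{wang2} introduced quasi-Hodge metrics instead. They depend on the choice of a
pluricanonical divisor, and he treated the case of curves. Takayama \cite{tak2}
studied one-parameter families by means of Narasimhan-Simha metrics, with {\it log
terminal} (klt) singularities as the relevant class. Neither work determines a metric
completion. That requires control of all real paths in a base of any dimension.

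In this paper we carry out the program for canonically polarized manifolds of every
dimension $n$, using a metric which involves no auxiliary divisor. Let $f:\X\to S$ be
a smooth family of such manifolds. The K\"ahler-Einstein metrics of the fibers induce
an $L^2$ metric $h$ on $E_m=f_*K_{\X/S}^m$. For $m\ge2$ the {\it $m$-th Ricci metric}
is
$$
(G_m)_{i\bar j}=-\partial_i\partial_{\bar j}\log\det h .
$$
It is semi-positive, and positive where the Kodaira-Spencer map is injective
\cite{bern}, \cite{schu}. We write $d_m$ for its path distance. For $n=1$, $G_2$ is
the negative of the Ricci curvature of the Weil-Petersson metric, whose completeness
is known from \cite{trapani}, \cite{lsy}.

Let $Z$ be an irreducible component, or any irreducible closed subvariety, of the
moduli space of canonically polarized $n$-folds. Let $\bar Z$ be its closure in the
projective moduli space of stable varieties \cite{kollar}. Let $\tilde Z$ be the
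normalization of $\bar Z$, and $\tilde Z^{\rm klt}$ the open subset parametrizing klt
(in particular, irreducible) varieties. Call $m\ge2$ {\it admissible} if on every
variety under consideration $mK$ is a very ample Cartier divisor without higher
cohomology. Every sufficiently divisible $m$ is admissible for $\bar Z$. The form
$G_m$ descends to a K\"ahler metric on a smooth dense Zariski open subset
$Z^\circ\subset Z$ (see \S6).

\begin{theorem}\label{main}
For every admissible $m$, the identity of $Z^\circ$ extends to a homeomorphism from
$\tilde Z^{\rm klt}$ onto the metric completion of $(Z^\circ,d_m)$. Closed bounded
subsets of the completion are compact.
\end{theorem}

The local statement behind it is quantitative.

\begin{theorem}\label{local}
Let $\X\to B$ be a stable family of $n$-folds over a smooth variety, with smooth
general fiber. Let $B^\circ$ be the locus of smooth fibers and let $m$ be admissible.
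Fix $t_1\in B^\circ$ and coordinates centered at a point $0\in B$.
\begin{itemize}
\item[(1)] If $X_0$ is not klt, then for all $t\in B^\circ$ near $0$,
$$
d_m(t_1,t)\ge\frac{\log\log(1/|t|)}{(4n+1)(4n+9)}-C .
$$
\item[(2)] If $X_0$ is klt, then for all $t,t'\in B^\circ$ near $0$,
$$
d_m(t,t')\le C\,\big|\log|t-t'|\big|^{-1/2}.
$$
\end{itemize}
\end{theorem}

\begin{corollary}\label{disk}
Let $\X\to\Delta$ be a projective family whose fibers over $\Delta^\times$ are
canonically polarized manifolds. For sufficiently divisible $m$ the following are
equivalent.
\begin{itemize}
\item[(1)] The puncture is at finite $G_m$ distance.
\item[(2)] After a finite base change the punctured family extends to a stable family
with klt central fiber.
\item[(3)] The K\"ahler-Einstein diameters of the fibers are bounded near $0$.
\end{itemize}
Likewise, a subset of $Z^\circ$ is $d_m$-bounded if and only if the diameters of its
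members are bounded.
\end{corollary}

The relation between (2) and (3) goes back to \cite{tak3}, \cite{ssw1}.

Since $E_m$ is not a Hodge bundle, the orbit theorems do not apply to it. Our
substitute is a universal inequality. For a canonically polarized manifold $X$ let $P$
be the K\"ahler-Einstein volume, normalized to have mass one, and put
$$
\Phi_m(X)=\max\Big\{\int_X|s|^2\log|s|^2\,dP\ :\ s\in H^0(X,K_X^m),\
\int_X|s|^2dP=1\Big\}.
$$
Up to sign the integral is Wehrl's entropy \cite{wehrl}. It is large when $s$
concentrates on a set of small volume.

\begin{theorem}\label{lip}
For every smooth family of canonically polarized $n$-folds over a connected manifold
and every $m\ge2$,
$$
|\Phi_m(X_t)-\Phi_m(X_{t'})|\le(4n+1)\,d_m(t,t').
$$
\end{theorem}

Theorem \ref{lip} is proved in \S2. After the uniform estimates of \S3, we prove the
two parts of Theorem \ref{local} in \S4 and \S5, and Theorem \ref{main} in \S6. In \S7
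we treat diameters and show that ``klt'' cannot be replaced by ``canonical''.

\section{The $m$-th Ricci Metrics $G_m$}

On a fiber we write $\omega=\sqrt{-1}\,g_{\alpha\bar\beta}dz^\alpha\wedge d\bar
z^\beta$ with ${\rm Ric}\,\omega=-\omega$, and
$\triangle=g^{\bar\beta\alpha}\partial_\alpha\partial_{\bar\beta}$. Put
$V=\int\omega^n$ and $P=\omega^n/V$. All $L^2$ norms are taken with respect to $P$. A
holomorphic section $s$ of $K^m$ satisfies
\begin{equation}\label{boch}
\triangle|s|^2=|\nabla s|^2-mn|s|^2 .
\end{equation}
The speed of a path $\gamma(\tau)$ in $S$ is given by
$|\gamma'|^2=(G_m)_{i\bar j}\dot t^i\overline{\dot t^j}$.

The fiberwise volume forms give a metric on $K_{\X/S}$. Its curvature $\Omega$
restricts to $\omega$ on each fiber. For a $(1,0)$-vector $\partial_t$ on $S$, let $v$
be its lift which is $\Omega$-orthogonal to the fiber. Let
$A^\alpha_{\bar\beta}=\partial_{\bar\beta}v^\alpha$, and let $c=\Omega_{v\bar v}$. We
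use the following results of Schumacher \cite{schu} and Berndtsson
\cite[Theorem 1.2]{bern}:
\begin{gather}
\nabla_\alpha A^\alpha_{\bar\beta}=0,\qquad (1-\triangle)c=|A|^2,\qquad c\ge0,
\label{schu}\\
\langle\Theta_{t\bar t}\,s,s\rangle\ge(m-1)\int c\,|s|^2dP .\label{bern}
\end{gather}
Here $A$ is the harmonic representative of the Kodaira-Spencer class, and $\Theta$ is
the curvature of $(E_m,h)$. In particular $\Theta\ge0$, and $G_m={\rm tr}\,\Theta$
vanishes only in directions with $A=0$.

Along a path $\gamma$ the flow of $v+\bar v$ identifies the fibers. It preserves
$\omega$, because $\Omega$ is closed, and so it preserves $P$. For a section $s(\tau)$
of $E_m$ along $\gamma$ we put $\dot s=\nabla_{v+\bar v}\,s$, using the Chern
connection of the line bundle $K^m_{\X/S}$.

\begin{lemma}\label{transport}
Let $s(\tau)$ be parallel for the Chern connection of $E_m$, with $\|s\|=1$. Then
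$\dot s=\bar\partial^*\beta$ for a $K^m$-valued $(0,1)$-form $\beta$ on the fiber, and
$$
(m-1)\|\beta\|^2\le\|\dot s\|^2\le\frac{mn+1}{m-1}\,|\gamma'|^2 .
$$
\end{lemma}

\begin{proof}
At a given time, extend $s$ to a holomorphic section of $E_m$ whose covariant
derivative vanishes at that point. This does not change $\dot s$, which then equals
$\nabla_vs$. Since $P$ is preserved, every holomorphic section $s'$ satisfies
$\langle\nabla_vs,s'\rangle=\partial_t\langle s,s'\rangle=0$. By Hodge theory
$\dot s=\bar\partial^*\beta$ with $\bar\partial\beta=0$. The Bochner-Kodaira identity
reads
\begin{equation}\label{bk}
\|\dot s\|^2=\|\nabla^{0,1}\beta\|^2+(m-1)\|\beta\|^2 ,
\end{equation}
which gives the first inequality.

As $\Omega(v,\partial_{\bar\beta})=0$, commuting derivatives and using (\ref{schu})
gives
$$
\nabla_{\bar\beta}\dot s=A^\alpha_{\bar\beta}\nabla_\alpha s
=\nabla_\alpha(A^\alpha_{\bar\beta}\,s).
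$$
Integrating by parts, $\|\dot s\|^2=\langle\bar\partial\dot s,\beta\rangle\le
\|As\|\,\|\nabla^{0,1}\beta\|$. Hence $\|\dot s\|\le\|As\|$ by (\ref{bk}). Finally, by
(\ref{boch}), (\ref{schu}) and (\ref{bern}),
$$
\|As\|^2=\int c\,(1-\triangle)|s|^2dP\le(mn+1)\int c\,|s|^2dP
\le\frac{mn+1}{m-1}\,{\rm tr}\,\Theta_{t\bar t}. \qedhere
$$
\end{proof}

\begin{proof} (of Theorem \ref{lip}.)
Let $s(\tau)$ be a parallel unit section. The function
$\zeta\mapsto|\zeta|^2\log|\zeta|^2$ is $C^1$ on $\mathbb{C}$, and
$\langle\dot s,s\rangle=0$. Therefore
$$
\frac{d}{d\tau}\int|s|^2\log|s|^2dP=2\,{\rm Re}\,\langle\dot s,s\log|s|^2\rangle
=2\,{\rm Re}\,\langle\beta,\bar\partial(s\log|s|^2)\rangle .
$$
The section $s\log|s|^2$ lies in $W^{1,2}$. Because $s$ is holomorphic, we have
$|\bar\partial(s\log|s|^2)|=|\nabla s|$ almost everywhere, and $\|\nabla s\|^2=mn$ by
(\ref{boch}). (For entire functions this is an identity of Carlen \cite{carlen}.) By
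Lemma \ref{transport} the derivative has absolute value at most
$$
\frac{2\sqrt{mn(mn+1)}}{m-1}\,|\gamma'|\le\frac{2mn+1}{m-1}\,|\gamma'|
\le(4n+1)|\gamma'| .
$$
Parallel transport is a bijection between unit spheres, so the maxima obey the same
bound.
\end{proof}

\section{Uniform Estimates for Stable Families}

In \S\S3--5, $f:\X\to B$ is as in Theorem \ref{local}. Thus $f$ is flat and
projective, its fibers are connected and semi-log canonical (slc), and $mK_{\X/B}$ is
Cartier and relatively very ample. The total space is normal, and $f$ is smooth
outside a subset of codimension two. We shrink $B$ around $0$ as needed. The letters
$c,C$ now denote positive constants independent of $t$.

A frame $z_0,\dots,z_N$ of $E_m$ embeds $\X$ in $\PP^N\times B$. On $X_t$ consider the
volume form and the K\"ahler form
$$
\mu_t=\Big(\sum z_j\bar z_j\Big)^{1/m},\qquad\theta=\ddb\log\mu_t .
$$
So $m\theta$ is the restriction of the Fubini-Study form. For $t\in B^\circ$ we have
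$$
\omega=\theta+\ddb u_t,\qquad\omega^n=e^{u_t}\mu_t ,
$$
and the K\"ahler-Einstein norms of the $z_j$ satisfy $\sum|z_j|^2=e^{-mu_t}$.

The Wronskian of any $n+1$ of the $z_j$ is a section of $K_{\X/B}^{m(n+1)+1}$ on the
smooth locus of $f$. Its $m$-th power $\sigma_I$ extends by normality to a section of
$\mathscr{O}_\X(m(n+1)+1)$. In Fubini-Study norms,
$$
J:=\theta^n/\mu_t={\rm const}\cdot\sum\nolimits_I|\sigma_I|^{2/m}\le C .
$$
Put $\ell=C-\log J$, with $C$ so large that $\ell\ge1$. Then $-c\,\ell$ is
$\theta$-plurisubharmonic ($\theta$-psh) for small $c$.

Estimates of the kind in the next three lemmas appear in \cite{dgg}, \cite{ssw1},
\cite{ssw2}. In particular a sharper form of Lemma \ref{tail} is
\cite[Theorem 1.3]{ssw2}. We include short proofs of what we need.

\begin{lemma}\label{integrals}
For $t\in B^\circ$ we have $\int_{X_t}\ell^{-n-1}d\mu_t\le C$. If $X_0$ is klt, then
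$\int_{X_t}J^{-\varepsilon}d\mu_t\le C$ for some $\varepsilon>0$.
\end{lemma}

\begin{proof}
By continuity it suffices to treat general $t$. Blow up the ideal $(\sigma_I)$ and
apply weak toroidalization \cite[Theorem 1.1]{adk}. We get projective birational
morphisms $Y\to\X$ and $B'\to B$ from smooth varieties, simple normal crossing
divisors $D_Y$ and $D'$, and a toroidal morphism $(Y,D_Y)\to(B',D')$. The divisor $D_Y$
contains the exceptional locus and the preimage of the singular fibers.

Finitely many relatively compact charts cover the part of $Y$ over a neighborhood of
$0$. In each chart $D_Y=\{x_1\cdots x_k=0\}$ with $|x_i|<1$ for $i\le k$, the remaining
coordinates are units, and the map to $B'$ is monomial. The general fibers lie in
cosets of an $n$-dimensional algebraic subgroup $T$ of the coordinate torus. Let $\nu$
be Haar measure on these cosets. Then
$$
\mu_t\asymp\prod_{i\le k}|x_i|^{2a_i}\,\nu,\qquad J\asymp\prod_{i\le k}|x_i|^{2b_i},
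$$
where $b_i\ge0$ and $a_i$ is the log discrepancy of $\{x_i=0\}$ for the pair
$(\X\times_BB',f^*D')$. A family of slc pairs over a smooth base, with
$\mathbb{Q}$-Cartier log canonical divisor, has slc total space even after the
preimage of a simple normal crossing divisor is added \cite[Theorem 4.54]{kollar}. So
$a_i\ge0$.

Let $I=\{i\le k: a_i+b_i>0\}$. We claim that ${\rm Lie}\,T$ contains no nonzero field
$\sum_{i\le k,\,i\notin I}c_ix_i\partial_i$. Such a field vanishes at a point where
exactly the $x_i$ with $i\le k$, $i\notin I$ vanish. As $\theta$ is a smooth form on
$Y$, the ratio $\theta^n/\nu$ would tend to zero there. This is impossible, because
$\theta^n/\nu\asymp\prod_{I}|x_i|^{2(a_i+b_i)}$.

By the claim, the $\log|x_i|$ with $i\in I$ or $i>k$ embed each coset, modulo the
maximal compact subgroup of $T$, as an affine $n$-plane of fixed direction. Hence
$r=-\sum_I\log|x_i|$ satisfies $\nu\{r\le R\}\le C(1+R)^n$ on each fiber of the chart.
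The first assertion follows, since $\ell^{-n-1}\mu_t\le C(1+r)^{-n-1}\nu$.

If $X_0$ is klt, choose one of the sections $\sigma_I$ which is nonzero on $X_0$, and
call it $\sigma$. For small $\varepsilon_0$ the pairs
$(X_t,\varepsilon_0\,{\rm div}\,\sigma)$ are log canonical for $t$ near $0$. The same
theorem gives $a_i\ge\varepsilon_0mb_i$. Thus
$J^{-\varepsilon}\mu_t\le Ce^{-cr}\nu$ for $\varepsilon=\varepsilon_0m/2$.
\end{proof}

We shall use linear projections $\pi=[y_0:\dots:y_n]$ whose center misses $X_0$. They
are finite of degree $d=\deg X_t$ on the nearby fibers. Let
$\vartheta=m^{-1}\ddb\log|y|^2$ on $\PP^n$. If $v$ is $\theta$-psh, then
$\tilde v=v+m^{-1}\log(|z|^2/|y|^2)$ is $\pi^*\vartheta$-psh, and $|\tilde v-v|\le C$.

Choose a linear form $\zeta$ taking $d$ distinct values on some fiber of
$\pi|_{X_0}$. Its characteristic polynomial over $\PP^n$ has coefficients holomorphic
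in $t$. The discriminant $D(t,y)$ is a form of degree $e=d(d-1)$ in $y$, with
$D(0,\cdot)\ne0$. We write $|D|$ for its Fubini-Study norm on $\X$. By normality,
$\X\to\PP^n\times B$ is \'etale over $\{D\ne0\}$, and each $Dz_j$ is a polynomial in
$y,\zeta$ with coefficients holomorphic in $t$.

\begin{lemma}\label{tail}
For $t\in B^\circ$ we have $u_t\le C$ and $P\{u_t<-R\}\le Ce^{-R/(4n+8)}$.
\end{lemma}

\begin{proof}
Write $u=u_t$. The maximum $U$ of $\tilde u$ along the fibers of $\pi$ is
$\vartheta$-psh on $\PP^n$, and $\int e^U\vartheta^n\le C\int e^u\theta^n\le CV$. Hence
$U\le C$ and $u\le C$.

For bounded $\theta$-psh $v$, put $P_v=(\theta+\ddb v)^n/V$ and let $\mathcal{E}(v)$ be
the Monge-Amp\`ere energy. It is concave, its differential at $v$ is $P_v$, and
\begin{equation}\label{energy}
(n+1)\,\mathcal{E}(v)\le\int v\,dP_v\le\mathcal{E}(v)\qquad\text{if }v\le0
\end{equation}
(see \cite{gz}). Let $\psi=-c\,\ell$ be $\theta$-psh. By Lemma \ref{integrals},
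$\int|\psi|\theta^n\le C$. Put
$$
v_k=4^{-k}\max(\psi,-16^k),\qquad v=\sum_{k\ge1}2^{-k}v_k .
$$
The measure $P_{v_k}$ is $(1-4^{-k})^n\theta^n/V$ plus a positive measure of mass at
most $n4^{-k}$, and $v_k\ge-4^k$. So $\mathcal{E}(v_k)\ge-C$ by (\ref{energy}), and
$\mathcal{E}(v)\ge-C$ by concavity. Also $v\le1-\frac12|\psi|^{1/4}$, so
$\int e^vd\mu_t\le C$ by Lemma \ref{integrals}. Concavity and Jensen's inequality give
$$
\mathcal{E}(v)-\mathcal{E}(u)\le\int(v-u)\,dP\le\log\Big(\frac1V\int e^vd\mu_t\Big)\le C .
$$
Thus $w=(u-C+v)/2\le0$ has bounded energy. Since $P_w\ge2^{-n}P$, (\ref{energy})
yields $\int|v|\,dP\le C$, and so $P\{\ell>\lambda\}\le C\lambda^{-1/4}$. Using
$P=e^u\mu_t/V$ and Lemma \ref{integrals} again,
$$
P\{u<-R\}\le C\lambda^{-1/4}+Ce^{-R}\lambda^{n+1}.
$$
Take $\lambda=e^{R/(n+2)}$.
\end{proof}

\begin{lemma}\label{klt}
Let $X_0$ be klt and $t\in B^\circ$.
\begin{itemize}
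\item[(1)] There is $\alpha>0$ such that $\int_{X_t}e^{-\alpha v}\theta^n\le C$ for all
$\theta$-psh $v$ with $\sup v=0$.
\item[(2)] $|u_t|\le C$ and $c\,\theta\le\omega\le CJ^{-1}\theta$.
\item[(3)] The Gram matrix $h(t)$ of $z_0,\dots,z_N$ satisfies $c\le h(t)\le C$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) Fix $\pi$ and a small closed ball $O\subset\{D(0,\cdot)\ne0\}$. The fiberwise
maximum of $\tilde v$ is $\vartheta$-psh with bounded supremum. So
$\sup\tilde v\ge-C$ on some sheet over $O$. Since $X_0$ is irreducible, all sheets over
$O$ are joined by chains of coordinate balls in $X_0\cap\{D\ne0\}$, and these chains
persist on $X_t$. The sub-mean value inequality along them bounds the $L^1$ norm of
$\tilde v$ on every sheet over $O$.

The fiberwise sum $v'$ of $\tilde v-C\le0$ is therefore a $(d\cdot\vartheta)$-psh
function on $\PP^n$ with bounded supremum. Skoda's theorem on $\PP^n$ gives
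$\int e^{-\alpha v'}\vartheta^n\le C$. As $v\ge v'\circ\pi-C$, we get
$\int e^{-\alpha v}\pi^*\vartheta^n\le C$. Finally
$\theta^n\le C\sum\pi_i^*\vartheta^n$ for finitely many projections whose Pl\"ucker
vectors span $\Lambda^{n+1}\mathbb{C}^{N+1}$.

(2) The density $\omega^n/\theta^n=e^{u_t}/J$ is bounded in
$L^{1+\varepsilon}(\theta^n)$ by Lemmas \ref{integrals} and \ref{tail}. Ko\l odziej's
estimate, in the uniform version \cite[Theorem 1.1]{dgg}, bounds the oscillation of a
Monge-Amp\`ere potential in terms of $n$, $p>1$, the $L^p$ norm of its density, and the
constants in (1). Since $\int e^{u_t}d\mu_t=V$ and $\mu_t(X_t)\le C$, we obtain
$|u_t|\le C$.

The Chern-Lu inequality gives
$\triangle(\log{\rm tr}_\omega\theta-Cu_t)\ge{\rm tr}_\omega\theta-C'$. So
$\theta\le C\omega$ by the maximum principle. The upper bound for $\omega$ follows from
the equation.

(3) For a linear form $s$ in the $z_j$,
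\begin{equation}\label{norm}
V\|s\|_t^2=\int_{X_t}|s|^2_{FS}\,e^{-(m-1)u_t}d\mu_t .
\end{equation}
Now use (2), the bounds $c\,\theta^n\le\mu_t$ and $\mu_t(X_t)\le C$, and the fact that
$X_0$ spans $\PP^N$.
\end{proof}

The last lemma compares two fibers, which may be singular.

\begin{lemma}\label{compare}
Fix a sufficiently small $a>0$. Let $t,t'\in B$ be near $0$, with $\delta=|t-t'|>0$.
There is a holomorphic injection $T:X_t\cap\{|D|>\delta^a\}\to X_{t'}$ such that
$$
{\rm dist}_{\PP^N}(x,Tx)\le\delta^{1/2},\qquad T^*\mu_{t'}=e^{O(\delta^{1/2})}\mu_t .
$$
If $X_0$ is klt and $t'\in B^\circ$, then moreover
$|u_{t'}(x')-u_{t'}(Tx)|\le\delta^{2/5}$ for every $x'\in X_{t'}$ within $\delta^{1/2}$
of $x$.
\end{lemma}

\begin{proof}
The constants in the exponents below do not depend on $a$. The roots of the
characteristic polynomial are bounded. So where $|D|>\delta^a$ they are at least
$\delta^{Ca}$ apart. The coefficients change by $O(\delta)$ from $t$ to $t'$. Hence each
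root at $t$ has a unique root at $t'$ within $\delta^{1-Ca}$. This defines $T$, with
$\pi T=\pi$, and the formula for $Dz_j$ gives the distance estimate.

The map $T$ preserves $\pi^*\vartheta^n$. We have
$$
\pi^*\vartheta^n/\mu_t={\rm const}\cdot|\sigma|^{2/m}(|z|/|y|)^{2n+2},
$$
where $\sigma$ is the $m$-th power of the Wronskian of the $y_j$. The section $\sigma$ is
holomorphic on $\X$, hence Lipschitz for the ambient distance. Its zeros lie in
$\{D=0\}$, so $|\sigma|\ge c|D|^C$ by the Nullstellensatz. This gives the estimate for
$T^*\mu_{t'}$.

Over a ball of radius $\delta^{Ca}$ about $\pi(x)$, the fiber $X_{t'}$ splits into
graphs which are $\delta^{Ca}$ apart and have slopes at most $\delta^{-Ca}$. On them
$J\ge\delta^{Ca}$. The points $x'$ and $Tx$ lie on the same graph. There $u_{t'}$ is
bounded and has Euclidean Laplacian $O(\delta^{-Ca})$ by Lemma \ref{klt}(2). The
interior gradient estimate gives the last assertion.
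\end{proof}

\section{The Case of Non-klt Limits}

\begin{proposition}\label{blowup}
If $X_0$ is not klt, then for $t\in B^\circ$ near $0$,
$$
\Phi_m(X_t)\ge\frac{1}{4n+9}\log\log\frac1{|t|}-C .
$$
\end{proposition}

\begin{proof}
On a resolution of some component of $X_0$ there is a divisor $\{x_1=0\}$ of log
discrepancy zero. (If $X_0$ is not normal, take a component of the conductor.) Near its
general point, $\mu_0$ is at least $c|x_1|^{-2}$ times Lebesgue measure, and
$|D|\ge c|x_1|^k$ for some $k$. Hence $\mu_0\{|D|>\eta\}\ge c\log(1/\eta)$ for small
$\eta$. Lemma \ref{compare}, applied to $X_0$ and $X_t$, gives
\begin{equation}\label{mass}
\mu_t(X_t)\ge c\log(1/|t|).
\end{equation}

Put $M=\int e^{-mu_t}dP$ and $F=e^{-mu_t}/M$. By H\"older's inequality
$M\ge(\mu_t(X_t)/V)^m$. Since $e^{-mu_t}=\sum|z_j|^2$, the function $F$ is a convex
combination of the functions $|z_j|^2/\|z_j\|^2$. By convexity of $x\log x$,
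$$
\Phi_m(X_t)\ge\int F\log F\,dP\ge0 .
$$
Let $b=1/(m(4n+9))$. Lemma \ref{tail} gives $\int F^bdP\le CM^{-b}$. Jensen's
inequality for the probability measure $F\,dP$ then yields
$$
(1-b)\int F\log F\,dP\ge-\log\int F^bdP\ge b\log M-C
\ge\frac{\log\mu_t(X_t)}{4n+9}-C .
$$
Combine this with (\ref{mass}).
\end{proof}

Theorem \ref{local}(1) follows from Proposition \ref{blowup} and Theorem \ref{lip}.

\section{The Case of klt Limits}

In this section $X_0$ is klt. Continuity of the K\"ahler-Einstein potentials in $t$ is
proved in \cite{ssw2}. But a continuous K\"ahler potential need not give finite
distances, so we need a rate. We obtain one by comparing fibers outside a set of
codimension two, using two projections at once.

Fix $\pi_1$, with discriminant $D_1$. As $X_0$ is normal, each component of
$X_0\cap\{D_1=0\}$ contains a smooth point of $X_0$. By Bertini's theorem, the
discriminant $D_2$ of a general second projection does not vanish at these finitely many
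points. So $D_1$ and $D_2$ have no common component on $X_0$, nor on the nearby fibers.
Scale them so that
$$
\psi=\log(|D_1|^2+|D_2|^2)\le-1,
$$
and put $\theta_\psi=me\,\theta+\ddb\psi\ge0$.

\begin{lemma}\label{codim}
For $t\in B^\circ$,
$$
\int_{X_t}(-\psi)\,(\theta+\theta_\psi)\wedge\omega^{n-1}\le C,\qquad
\int_{X_t}|\nabla\psi|^2dP\le C .
$$
\end{lemma}

\begin{proof}
First take $\theta$ in place of $\omega$. By Crofton's formula, $\theta_\psi/2\pi$ is
the average of the divisors $\Gamma_\lambda=\{\lambda_1D_1+\lambda_2D_2=0\}$ over unit
vectors $\lambda\in\mathbb{C}^2$. On $\Gamma_\lambda$ we have
$\psi=\log|\bar\lambda_1D_2-\bar\lambda_2D_1|^2$.

The integral $\int_\Gamma\log|Q|\,\theta^{\dim\Gamma}$ is continuous in an effective
cycle $\Gamma$ and a form $Q$ meeting it properly. Indeed, up to constants it is the
difference of the logarithmic Mahler measures of the Chow forms of
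$\Gamma\cdot{\rm div}\,Q$ and $\Gamma$ \cite[\S4.3]{bgs}. All the intersections here are
proper, also at $t=0$. So $\int(-\psi)\theta_\psi\wedge\theta^{n-1}$ and
$\int(-\psi)\theta^n$ are bounded.

Let $\psi'\le0$ be a smooth $me\,\theta$-psh truncation of $\psi$. For a closed
positive current $S$ of bidimension $(1,1)$,
$$
\int(-\psi')(\omega-\theta)\wedge S=-\int u_t\,\ddb\psi'\wedge S
\le2me\sup|u_t|\int\theta\wedge S .
$$
We may therefore replace the factors $\theta$ by $\omega$ one at a time and let $\psi'$
decrease to $\psi$. This gives the first bound. The second follows from it, since
$$
\int|\nabla\max(\psi,-R)|^2dP=-\int\max(\psi,-R)\,\triangle\psi\,dP . \qedhere
$$
\end{proof}

\begin{proposition}\label{modulus}
For $t,t'\in B^\circ$ near $0$ we have
$|h(t)-h(t')|\le C\,\big|\log|t-t'|\big|^{-2}$.
\end{proposition}

\begin{proof}
Put $\delta=|t-t'|$ and $L=|\log\delta|$. For $i=1,2$, Lemma \ref{compare} gives maps
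$T_i:U_i=X_t\cap\{|D_i|>\delta^a\}\to X_{t'}$. Set
$$
w_i=\log\big(T_i^*\omega_{t'}^n/\omega_t^n\big)=u_{t'}\circ T_i-u_t+O(\delta^{1/2}).
$$
Then $|w_i|\le C$, and $|w_1-w_2|\le C\delta^{2/5}$ on $U_1\cap U_2$. Both metrics are
K\"ahler-Einstein, so $T_i^*\omega_{t'}=\omega_t+\ddb w_i$. The arithmetic-geometric
mean inequality gives
$$
\triangle w_i\ge ne^{w_i/n}-n\ge w_i .
$$

We glue the two functions. By Lemma \ref{klt}(2), $\triangle\log|D_i|\ge-C_1$ on
$U_i$. So
$$
\hat w_i=w_i+\delta^{1/3}(\log|D_i|-C_1)
$$
also satisfies $\triangle\hat w_i\ge\hat w_i$. Let
$U=\{\max_i|D_i|>\delta^{a/2}\}$. At points of $U_1\cap U$ with $|D_1|<2\delta^a$ we
have $\hat w_2>\hat w_1$ for small $\delta$, and symmetrically. Therefore
$$
w=\max(0,\hat w_1,\hat w_2),
$$
with undefined entries omitted, is continuous on $U$. It satisfies $0\le w\le C$, and
$\triangle w\ge w$ in the sense of distributions.

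Let $\chi=\chi_0(\psi/L)$, where $0\le\chi_0\le1$ is a fixed smooth function equal to
$0$ on $(-\infty,-a/2]$ and to $1$ on $[-a/4,\infty)$. Then $\chi$ has compact support
in $U$. On the support of $d\chi$ we have $-\psi\ge aL/4$, so there
$$
|\triangle\chi|\le CL^{-2}\big(|\psi|\,|\triangle\psi|+|\nabla\psi|^2\big).
$$
By Lemma \ref{codim},
\begin{equation}\label{l1}
\int\chi w\,dP\le\int w\,\triangle\chi\,dP\le CL^{-2}.
\end{equation}

On $U'=\{|D_1|>\delta^{a/8}\}$ we have $\chi=1$ and
$u_{t'}\circ T_1\le u_t+w+C\delta^{1/4}$. Lemma \ref{klt}(1), applied to
$\log|D_1|$, shows that $X_t\setminus U'$ has $\theta^n$-volume at most $C\delta^c$. By
Lemma \ref{integrals} and H\"older's inequality, the same holds for $\mu_t$ with a
smaller $c$.

Let $s$ be a linear form with coefficient vector of length one. Restrict the integral
(\ref{norm}) for $t'$ to $T_1(U')$ and pull it back. This gives
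$$
\|s\|_{t'}^2\ge\|s\|_t^2-C\int_{U'}w\,dP-C\delta^c\ge\|s\|_t^2-CL^{-2}
$$
by (\ref{l1}). Exchanging $t$ and $t'$ completes the proof.
\end{proof}

By Lemma \ref{klt}(3), the potential $p=-\log\det h$ of $G_m$ extends to a continuous
psh function near $0$, with modulus of continuity $C|\log r|^{-2}$. Theorem
\ref{local}(2) is now a case of the next lemma. Its proof adapts an argument used for
H\"older potentials in \cite{li}.

\begin{lemma}\label{morrey}
Let $p$ be psh on a ball in $\mathbb{C}^k$, with modulus of continuity
$C|\log r|^{-2}$, and smooth outside a proper analytic subset $\Sigma$. Then on a
smaller ball the distance defined by $(p_{i\bar j})$, using paths which avoid $\Sigma$,
is at most $C\big|\log|t-t'|\big|^{-1/2}$.
\end{lemma}

\begin{proof}
The mean $\bar p(r)$ of $p$ on the sphere of radius $r$ about a point $x$ is convex in
$\log r$. Hence, with the Euclidean Laplacian,
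$$
r^{2-2k}\int_{B(x,r)}\triangle p=C\,r\bar p'(r)
\le C\,\frac{\bar p(\sqrt r)-\bar p(r)}{|\log r|}\le C|\log r|^{-3}.
$$
Let $F$ be the minimum of $1$ and the distance from $t$. Outside $\Sigma$ it is locally
Lipschitz with $|\nabla F|^2\le C\triangle p$. So $F\in W^{1,2}$ across $\Sigma$. By
Poincar\'e's inequality its mean oscillation on $B(x,r)$ is at most
$C|\log r|^{-3/2}$. Summing over dyadic radii gives the modulus $C|\log r|^{-1/2}$ for
$F$.
\end{proof}

\section{The Finite Distance Boundary}

We recall the facts on moduli that we need from \cite[Chapter 8]{kollar}. Let $H$ be
the reduced parameter space of $m$-canonically embedded members of $\bar Z$. It carries
a stable family and is locally embedded in the Hilbert scheme. The group
${\rm PGL}(N+1)$ acts on it properly, with geometric quotient $\bar Z$. The normalization
$\tilde H$ has quotient $\tilde Z$, and both quotient maps are open.

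Let $Z^\circ\subset Z$ be any smooth dense Zariski open subset whose preimage $H^\circ$
is smooth over it. The form $G_m$ on $H^\circ$ is invariant. By \S2 its kernel is the
tangent space to the orbits. So it descends to a K\"ahler metric on $Z^\circ$. Paths
lift, and orbits are connected, so distances may be computed on either space. Let
$B\to\tilde H$ be a resolution which is an isomorphism over $H^\circ$.

\begin{proof} (of Theorem \ref{main}.)
Let $\hat Z$ be the completion.

{\it Construction of the map.} By \S5, the map $H^\circ\to Z^\circ$ extends to a
continuous map $\iota:B^{\rm klt}\to\hat Z$. We claim that $\iota$ is constant on each
fiber of $B^{\rm klt}\to\tilde H^{\rm klt}$. Such a fiber is compact and connected. Use a
frame of $E_m$ pulled back from $H$. Then $p$ is psh near the fiber, hence constant on
it.

Let $\gamma$ be a small holomorphic disk in the fiber. Let $\gamma_j\to\gamma$ be
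translates of it in a chart, not contained in $B\setminus H^\circ$. The functions
$p\circ\gamma_j$ converge uniformly to a constant, so their Laplacians tend to zero in
mass on compact sets. Put $F=d_m(\iota\gamma(0),\iota(\cdot))$. The Dirichlet integrals
of $F\circ\gamma_j$ then tend to zero on compact sets, and the uniform limit
$F\circ\gamma$ is constant. Any two points of the fiber are joined by a chain of such
disks, which proves the claim.

So $\iota$ descends to $\tilde H^{\rm klt}$. By continuity it is invariant under the
group. It therefore defines a continuous map $\iota:\tilde Z^{\rm klt}\to\hat Z$.

{\it Properness.} Let a sequence in $Z^\circ$ converge to a point of
$\tilde Z\setminus\tilde Z^{\rm klt}$. A subsequence lifts to a convergent sequence in
$B$, so it is $d_m$-unbounded by Theorem \ref{local}(1). Since $\tilde Z$ is compact and
$Z^\circ$ is dense, the preimage under $\iota$ of a closed bounded set is compact. Thus
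$\iota$ is proper. Its image is dense, so it is onto.

{\it Injectivity.} Let $q\in H^{\rm klt}$. Choose a compact neighborhood $W$ of $q$ on
which the bounds of Lemma \ref{klt} hold. For large $k$ and small $W$, the map sending
$t$ to the degree $k$ part $I_k(t)$ of the ideal of $X_t$ embeds $W$ in a Grassmannian.

Let $\gamma$ be a path in $Z^\circ$ starting at the image of a point
$t(0)\in H^\circ$ near $q$. Parallel transport of the basis $z_0,\dots,z_N$ gives a lift
$t(\tau)\in H^\circ$. The Gram matrix of the transported basis is constant. So while
$t(\tau)\in W$, this basis differs from the given frame at $t(\tau)$ by a scalar which is
bounded above and below. In particular $|z_j(\tau)|\le C$ pointwise.

For a form $Q$ of degree $k$, Lemma \ref{transport} and the Leibniz rule show that
$\|Q(z(\tau))\|$ changes at rate at most $C|Q|\,|\gamma'|$. On the other hand
$$
\|Q(z(\tau))\|^2\ge c\int_{X_{t(\tau)}}|Q|^2_{FS}\,\theta^n
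\ge c\,{\rm dist}\big(Q,I_k(t(\tau))\big)^2 .
$$
The last inequality holds because the fibers are reduced, so the integral is a
continuous family of Hermitian forms on $W$ with kernels $I_k(t)$. Taking
$Q\in I_k(t(0))$, we find
$$
{\rm dist}\big(I_k(t(0)),I_k(t(\tau))\big)\le C\,{\rm length}(\gamma)
$$
as long as the lift stays in $W$. Hence a short path starting near $q$ stays near $q$.

Now suppose that $\iota(x)=\iota(x')$. Choose $x_j\to x$ and $x_j'\to x'$ in $Z^\circ$,
joined by paths $\gamma_j$ whose lengths tend to zero. Lift the $x_j$ to a convergent
sequence in $H$. By what we just proved, the $\gamma_j$ shrink to a point of $\bar Z$.
They are connected and $\tilde Z\to\bar Z$ is finite, so they shrink to $x$ in
$\tilde Z$. Thus $x'=x$.

A proper continuous bijection between these spaces is a homeomorphism, and the theorem
follows.
\end{proof}

\section{Remarks on Diameters and Canonical Singularities}

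\begin{proof} (of Corollary \ref{disk}.)
Consider first a stable family as in \S3. A diameter bound gives
$\sup|s|^2\le C\|s\|^2$, by (\ref{boch}) and the mean value inequality under a lower
Ricci bound. It therefore bounds $\Phi_m$. So if $X_0$ is not klt, the diameter of
$X_t$ tends to infinity as $t\to0$, by Proposition \ref{blowup}.

If $X_0$ is klt the diameters are bounded, by the following argument from \cite{fgs}.
For $x\in X_t$, let $\kappa$ be the $P$-measure of the geodesic ball $B(x,2)$. Let
$\eta$ be a cut-off function supported in this ball and equal to $1$ on $B(x,1)$. Put
$$
F=c_0\big(1+\kappa^{-1/(2+\varepsilon)}\eta\big),
$$
with $c_0\in[\frac12,1]$ chosen so that $\int F\,dP=1$. By the Cauchy-Schwarz
inequality, $F\omega^n/\theta^n$ is bounded in $L^{1+\varepsilon/2}(\theta^n)$. As in
Lemma \ref{klt}, the solution of $(\theta+\ddb v)^n=F\omega^n$ with $\sup v=0$ is
uniformly bounded. It satisfies $\triangle(v-u_t)\ge nF^{1/n}-n$.

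For a large constant $C$, the maximum of $v-u_t-C\,{\rm dist}(x,\cdot)^2$ is attained
in $B(x,1)$. Laplacian comparison at that point gives $F\le C'$ there. So
$\kappa\ge c$ for every $x$, and the diameter is bounded.

These two statements and Theorem \ref{main} give the assertion on subsets of
$Z^\circ$. For a family over $\Delta$, let $Z$ be the Zariski closure of the image of
$\Delta^\times$. After shrinking and a finite base change, the moduli map lifts to a
holomorphic map $\Delta\to B$. The fiber over the image of $0$ is the unique stable
limit. If it is klt, then (3) holds, and (1) follows from Lemma \ref{morrey} applied to
the pull-back of $p$. If it is not, then (1) and (3) both fail.
\end{proof}

\begin{remark}
A klt stable curve is smooth, so Theorem \ref{main} says that $G_m$ is complete on the
moduli space of curves for $m\ge3$. A Gorenstein klt variety has canonical
singularities. So among Gorenstein stable limits, those at finite distance are exactly
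the canonical ones, as in the proposal of \cite{wang2}.

In general non-canonical limits do occur at finite distance. Degenerate the Veronese
surface to the cone over the rational normal quartic, and take the double covers
branched along a general quartic section. This is a stable family of octic double
planes. Its central fiber has two quotient singularities of type $\frac14(1,1)$, which
are klt but not canonical.
\end{remark}

\begin{remark}
Two parts of the proposal in \cite{wang2} are not addressed here. We assume that the
canonical bundle is ample, and not merely semi-ample. Also, although Theorem \ref{lip}
holds for all $m\ge2$, the admissible values of $m$ depend on $Z$ and not only on $n$.
\end{remark}

\end{document}
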